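\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,booktabs,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\DeclareMathOperator{\FPL}{FPL}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\asym}{\mathbf{ASym}}
\newcommand{\pb}{\pi^{\bullet}}
\newcommand{\pw}{\pi^{\circ}}
\newcommand{\Tn}{\widetilde{T}}
\setlist[enumerate]{label=(\roman*)}

\title[A two-colour Razumov--Stroganov correspondence]{A two-colour Razumov--Stroganov correspondence and Robbins polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Drawn as a fully packed loop configuration, an alternating sign matrix has a black link pattern, a white link pattern and a number of closed loops. The Razumov--Stroganov correspondence describes the distribution of one link pattern. We determine the joint distribution of all three statistics. For every loop weight, the matrix of generating functions intertwines the Temperley--Lieb Hamiltonians of the two colours. Its product with the meander matrix is an $n\times n$ determinant of commuting operators, and the eigenvalues of this product are given by \emph{modified Robbins polynomials} at Bethe roots. For loop weight one, we recover the theorem of Cantini and Sportiello and extend it to arbitrary spectral parameters.
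\end{abstract}

\maketitle

\section{Introduction}

The Razumov--Stroganov correspondence, conjectured in \cite{RS04} and proved by Cantini and Sportiello \cite{CS11}, expresses the ground state of the dense $O(1)$ loop model as a sum over alternating sign matrices (ASMs):
\begin{equation}\label{eq:RS}
H\sum_{F\in\FPL(n)}\pb(F)=2n\sum_{F\in\FPL(n)}\pb(F)\qquad\text{if }\tau=1.
\end{equation}
Here, ASMs of order $n$ are encoded as \emph{fully packed loop configurations} (FPLs), which decompose a square grid into black and white paths. The link pattern $\pb(F)$ records how the black paths pair up their $2n$ endpoints, and $H=e_1+\dots+e_{2n}$ is the periodic Temperley--Lieb Hamiltonian with loop weight $\tau$. Precise definitions are given in Section~\ref{sec:fpl}.

An FPL also has a white link pattern $\pw(F)$ and a number $\ell(F)$ of closed loops of either colour. The triple $(\pb,\pw,\ell)$ goes back to Wieland \cite{Wie00}, who proved that its distribution has a dihedral symmetry. Identity~\eqref{eq:RS} uses one of these three statistics, and it describes one eigenvector of $H$ at one value of $\tau$. In this paper, we show that it belongs to a correspondence between the whole triple and the whole spectrum, valid for all $\tau$. Its simplest form is the following.

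\begin{thm}\label{thm:intertwine}
For every positive integer $n$ and every loop weight $\tau$,
\[
\sum_{F\in\FPL(n)}\tau^{\ell(F)}\,H\pb(F)\otimes\pw(F)
=\sum_{F\in\FPL(n)}\tau^{\ell(F)}\,\pb(F)\otimes H\pw(F).
\]
\end{thm}

Setting $\tau=1$ and forgetting the white pattern gives \eqref{eq:RS}. We derive Theorem~\ref{thm:intertwine} from a formula for the joint distribution. Define two matrices, indexed by link patterns, by
\[
\Psi_n(\pi,\rho)=\sum_{\substack{F\in\FPL(n)\\ \pb(F)=\pi,\ \pw(F)=\rho}}\tau^{\ell(F)},
\qquad
G_n(\pi,\rho)=\tau^{\#\text{ cycles of }\pi\cup\rho}.
\]
The second is the \emph{meander matrix} \cite{DGG97}. Let $\sigma$ be the rotation of link patterns. For $J\subsetneq\mathbb Z/2n\mathbb Z$, let $e_J$ be the product of the $e_j$ with $j\in J$, where $e_j$ stands to the left of $e_{j+1}$ whenever both occur. We put
\[
t_k=\sigma\sum_{|J|=k}e_J\quad(0\le k<2n),\qquad t_{2n}=\sigma^{-1},\qquad t_k=0\quad(k<0).
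\]
These operators commute, since they are the coefficients of the transfer matrix $t(c)=\sum_{k=0}^{2n}t_kc^k$ of the loop model. Note that $t_0=\sigma$ and $t_1=\sigma H$. Our main result, proved in Section~\ref{sec:proof}, reads as follows.

\begin{thm}\label{thm:det}
For every positive integer $n$ and $\tau=q+q^{-1}$,
\begin{equation}\label{eq:det}
\Psi_nG_n=\det_{0\le i,j\le n-1}\left(q\,t_{i-j}+q^{-1}(-1)^j\binom{j}{n-1-i}\tau^{i+j+1-n}\right).
\end{equation}
\end{thm}

Both sides are operators on the span of the link patterns. The matrix $G_n$ is invertible over $\mathbb Q(\tau)$, so \eqref{eq:det} determines the number of ASMs with any given black pattern, white pattern and number of loops.

Our third theorem gives the spectrum of $\Psi_nG_n$ in terms of the modified Robbins polynomials $R^{\ast}_{\boldsymbol k}$ of \cite{FS23,FH25}, which we recall in Section~\ref{sec:robbins}. We call a polynomial $\theta(c)$ an \emph{eigenvalue of $t(c)$} if $t(c)v=\theta(c)v$ for some $v\ne0$ independent of $c$. By \eqref{eq:det}, we then have $\Psi_nG_nv=\Lambda(\theta)v$ for a number $\Lambda(\theta)$, and all eigenvalues of $\Psi_nG_n$ arise in this way.

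\begin{thm}\label{thm:spectrum}
Let $q$ be a nonzero complex number, $\tau=q+q^{-1}$, and let $\theta(c)$ be an eigenvalue of $t(c)$. Then there is a polynomial $Q(c)=c^m\prod_{j=1}^{n-2m}(1-cX_j)$, with all $X_j\neq0$, that solves Baxter's equation
\begin{equation}\label{eq:TQ}
\theta(c)Q(c)=q^{-1}c^n\,Q\!\left(-\tau-\frac1c\right)+q\,c^{2n}(-\tau-c)^n\,Q\!\left(\frac{-1}{\tau+c}\right).
\end{equation}
If $m=0$, then
\begin{equation}\label{eq:eigenvalue}
\Lambda(\theta)=\prod_{j=1}^n\left(X_j+q^{-1}\right)R^{\ast}_{(0,1,\dots,n-1)}(X_1,\dots,X_n;1,1,\tau).
\end{equation}
If $m>0$, then \eqref{eq:eigenvalue} holds after completing $X_1,\dots,X_{n-2m}$ by $m$ copies of the pair $\lambda,\,-1/(\lambda+\tau)$ and letting $\lambda\to\infty$.
\end{thm}

The $X_j$ are the \emph{Bethe roots} of $\theta$. Equation~\eqref{eq:TQ} is classical \cite{Bax82}, and the new assertion is \eqref{eq:eigenvalue}.

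Let us place these results in context. Our starting point is the work of Fischer and H\"ongesberg \cite{FH25}, continued in \cite{FG26,GK26}. They proved a Littlewood-type identity that relates the polynomials $R^{\ast}_{\boldsymbol k}(x_1,\dots,x_n;1,1,w)$ to a six-vertex model with weights $1-xy$ and $x+y+wxy$, and they asked for a representation-theoretic meaning. We do not interpret their identity itself, but Theorem~\ref{thm:spectrum} gives such a meaning to the member of the family that generates ASMs. Its values give the eigenvalues of an operator in a representation of the periodic Temperley--Lieb algebra. This operator is in turn defined by counting ASMs, and $w$ becomes the weight of a loop.

The closest earlier results are Wieland's theorem, the correspondence \eqref{eq:RS} and its one-parameter refinement \cite{CS11,CS14}, and the multi-parameter sum rule of Di Francesco and Zinn-Justin \cite{DZ05}. Apart from the first, they concern one colour and $\tau=1$. A correspondence for both colours has been sought by Cantini and Sportiello \cite{Spo25}. Those of their conjectures that are known to us relate vertically symmetric FPLs to Littlewood--Richardson coefficients, and they are not treated here. We know of no earlier formula for $\Psi_n$.

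The proof has two steps. First, a sequence of local moves turns FPLs into two-coloured osculating paths without changing $(\pb,\pw,\ell)$. These paths admit $2n$ spectral parameters that are compatible with both link patterns. Second, we regard their partition function as an operator and evaluate it by the technique of Korepin and Izergin \cite{Kor82,Ize87}, which Kuperberg \cite{Kup96} introduced to the enumeration of ASMs.

Several ingredients are borrowed. The local move is Wieland's. Performing such moves in a different order is an idea of Striker and Williams \cite{SW12}, and the orientations that keep track of them appear in the theory of $\mathfrak{sl}_4$-webs \cite{GPPSS}. The integrability of the two-colour loop model in the bulk is known from \cite{DN04,JZ04}.

\subsection*{Outline of the paper}
Section~\ref{sec:fpl} contains the definitions and two examples. In Section~\ref{sec:sixvertex}, we pass to a two-coloured six-vertex model, and in Section~\ref{sec:transfer}, we collect properties of the transfer matrix. Theorems~\ref{thm:intertwine} and~\ref{thm:det} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:spectrum} in Section~\ref{sec:robbins}. In Section~\ref{sec:recover}, we recover \eqref{eq:RS}, extend it to arbitrary spectral parameters and pose two problems.

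\section{Fully packed loop configurations}\label{sec:fpl}

Let $\mathcal G_n$ be the square grid with $n^2$ vertices of degree $4$, so that there are $n$ \emph{external edges} on each side. Rows are numbered from bottom to top and columns from left to right.

\begin{dfn}
A \emph{fully packed loop configuration} of order $n$ is a colouring of the edges of $\mathcal G_n$ in black and white such that
\begin{itemize}
\item every vertex meets two edges of each colour;
\item the colours of the external edges alternate around the boundary, and the left external edge of row $1$ is black.
\end{itemize}
\end{dfn}

The set $\FPL(n)$ of these colourings is in bijection with the ASMs of order $n$, see \cite{Pro01}. The edges of either colour form $n$ paths and possibly some closed loops. Starting at the southwest corner, we label the black external edges clockwise by $1,\dots,2n$ and the white ones counterclockwise by $n+1,\dots,2n,1,\dots,n$. The paths then define two \emph{link patterns} $\pb(F)$ and $\pw(F)$, that is, noncrossing perfect matchings of $\{1,\dots,2n\}$.

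Let $V_n$ be the vector space whose basis is the set of link patterns. We draw a link pattern inside a disc, read its labels modulo $2n$, and let diagrams act by attaching them to the boundary. Every closed loop is replaced by a factor $\tau$. The operator $e_i$ multiplies $\pi$ by $\tau$ if $\{i,i+1\}\in\pi$, and otherwise replaces the arcs $\{i,a\}$ and $\{i+1,b\}$ by $\{i,i+1\}$ and $\{a,b\}$. The rotation $\sigma$ decreases every label by $1$.

The bilinear form $(\pi,\rho)=G_n(\pi,\rho)$ glues two discs together, so $(e_iu,v)=(u,e_iv)$. The diagonal entries of $G_n$ equal $\tau^n$ and all other entries have smaller degree. Hence $G_n$ is invertible over $\mathbb Q(\tau)$.

\begin{exm}
For $n=2$, the rotation $\sigma$ swaps the two link patterns, $H=2\tau+2\sigma$ and $G_2=\tau^2+\tau\sigma$. The right-hand side of \eqref{eq:det} is
\[
\det\begin{pmatrix}q\sigma&-q^{-1}\\ q(2\tau\sigma+2)+q^{-1}&q\sigma-q^{-1}\tau\end{pmatrix}=\tau^2+\tau\sigma,
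\]
and $\Psi_2$ is indeed the identity matrix.
\end{exm}

\begin{exm}
For $n=4$, sort the link patterns into three classes, according to whether $4$, $3$ or $2$ arcs join cyclic neighbours. Let $\bar H$ be the action of $H$ on the classes, and let $\bar\Psi$ be obtained by summing $\Psi_4$ over them. Then
\[
\bar H=\begin{pmatrix}4\tau&2&2\\4&3\tau+2&4\\0&1&2\tau\end{pmatrix},
\qquad
\bar\Psi=\begin{pmatrix}2\tau+4&8&0\\8&16&0\\0&0&4\end{pmatrix}.
\]
The last row of $\bar\Psi$ counts the four FPLs that consist of parallel staircases. The other rows are forced by Theorem~\ref{thm:intertwine}, which gives $\bar H\bar\Psi=\bar\Psi\bar H^{\mathsf T}$. The total $40+2\tau$ accounts for the $42$ FPLs, two of which have a loop around the central face.
\end{exm}

\section{Two-coloured six-vertex model configurations}\label{sec:sixvertex}

In this section, we replace FPLs by configurations in which all black endpoints are adjacent. Four edges meeting at a vertex can be paired without a crossing in two ways. The \emph{$\alpha$-tile} joins west to north and south to east. The \emph{$\beta$-tile} joins west to south and north to east.

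\begin{dfn}
A \emph{two-coloured six-vertex model configuration} of order $n$ is a colouring of the edges of $\mathcal G_n$, together with a choice of a tile at every monochromatic vertex, such that
\begin{itemize}
\item at every vertex, the west and south edges include as many black edges as the north and east edges;
\item the external edges are black on the left and top sides and white on the right and bottom sides.
\end{itemize}
\end{dfn}

At a vertex that is not monochromatic, we join the edges of equal colour. With the labelling rule of Section~\ref{sec:fpl}, both ends of row $i$ are labelled $i$ and both ends of column $j$ are labelled $n+j$. This defines $\pb(C)$, $\pw(C)$ and $\ell(C)$ for every configuration $C$.

\begin{prop}\label{prop:bijection}
There is a bijection that preserves $\pb$, $\pw$ and $\ell$ between $\FPL(n)$ and the two-coloured six-vertex model configurations of order $n$ without $\alpha$-tiles.
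\end{prop}

\begin{proof}
Index the faces of $\mathcal G_n$ by $(i,j)$, $0\le i,j\le n$, with $(0,0)$ in the southwest. The outer faces have three edges, or two in the corners. A \emph{height function} $h$ assigns integers to the faces so that neighbouring values differ by $1$. It defines an orientation: a horizontal edge points east if and only if the higher face is above it, and a vertical edge points north if and only if the higher face is to its right. The height differences around a vertex add up to zero. It follows that every vertex is a source, a sink or a \emph{transit vertex}, at which both horizontal edges point the same way and both vertical edges point the same way.

An \emph{$h$-configuration} is a colouring of the edges with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Every source and every sink meets two edges of each colour.
\item At a transit vertex, as many black edges enter as leave.
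\item A horizontal external edge is black if and only if it points into the grid. A vertical external edge is black if and only if it points out of the grid.
\end{enumerate}
At a monochromatic vertex, which must be a transit vertex, we join the two incoming edges and the two outgoing edges. Elsewhere we join edges of equal colour. External edges are labelled as before. For $h(i,j)=i+j$, we obtain the two-coloured six-vertex model configurations without $\alpha$-tiles. For $h(i,j)=(i+j)\bmod 2$, all vertices are sources or sinks, and we obtain the FPLs.

We can pass from the first of these functions to the second by repeatedly lowering a face of maximal height by $2$, as long as that height is at least $2$. The face $(0,0)$ is never lowered. It therefore suffices to treat one step, in which a face $f\ne(0,0)$ that is higher than all its neighbours is lowered. This reverses the edges of $f$.

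Let $v$ be a vertex of $f$. Call its two edges on $f$ \emph{inner} and its other two edges \emph{outer}. The inner edges both enter $v$ or both leave $v$, and the same is then true of the outer edges. Thus the step turns a transit vertex into a source or sink, and conversely. Call $v$ \emph{mixed} if its inner edges have different colours. Conditions (a) and (b) and the joining rule amount to the following.
\begin{itemize}
\item If $v$ is mixed, then its outer edges have different colours, and each is joined to the inner edge of its colour.
\item If $v$ is not mixed, then its outer edges have a common colour and are joined to each other. This is the colour of the inner edges at a transit vertex, and the opposite colour at a source or sink.
\end{itemize}
If $f$ has four mixed vertices, we keep the colouring. Otherwise, we change the colour of every edge of $f$. The set of mixed vertices stays the same, so this is a bijection between the configurations before and after the step.

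If $f$ is a square with no mixed vertex, one closed loop changes its colour. If it has two mixed vertices, they are connected along $f$ by one black and one white path, both before and after the step. If it has four, nothing changes. Finally, if $f$ is an outer face, then its two external edges have different colours by (c), and it has exactly one mixed vertex. This vertex is connected along $f$ to the black and to the white external edge, and the step swaps these two endpoints. Since $f\ne(0,0)$, they keep their labels. In all cases, $\pb$, $\pw$ and $\ell$ are preserved.
\end{proof}

We now introduce spectral parameters. Until the end of Section~\ref{sec:proof}, $q$ is an indeterminate and $\tau=q+q^{-1}$. Let
\[
\alpha(x,y)=\frac{qy-q^{-1}x}{q-q^{-1}},\qquad
\beta(x,y)=\frac{x-y}{q-q^{-1}},\qquad
\gamma(x,y)=\frac{\alpha(x,y)}{\beta(x,y)}.
\]
We have $\alpha(x,x)=x$ and
\begin{equation}\label{eq:crossing}
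\alpha(q^2x,y)=q\,\beta(y,x),\qquad \beta(q^2x,y)=q\,\alpha(y,x).
\end{equation}
The vertex in row $i$ and column $j$ has the parameters $(x_i,y_j)$ and the weight shown in Table~\ref{tab:weights}. The weight $\wt(C)$ of a configuration is $\tau^{\ell(C)}$ times the product of its vertex weights.

\begin{table}[htbp]
\centering
\begin{tabular}{lc}\toprule
local configuration & weight\\\midrule
monochromatic, $\alpha$-tile & $\alpha(x,y)$\\
monochromatic, $\beta$-tile & $\beta(x,y)$\\
horizontal edges of one colour, vertical edges of the other & $\beta(x,y)$\\
west and north black, south and east white & $y$\\
west and north white, south and east black & $x$\\\bottomrule
\end{tabular}
\medskip
\caption{Weights of a vertex with parameters $(x,y)$.}\label{tab:weights}
\end{table}

We regard the partition function as the operator $Z_n=Z_n(x_1,\dots,x_n;y_1,\dots,y_n)$ on $V_n$ given by
\[
Z_nv=\sum_C\wt(C)\,\bigl(\pw(C),v\bigr)\,\pb(C),
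\]
with $Z_0=1$. In words, $v$ is glued to the white endpoints, and the result is read off at the black ones. Every row starts black and ends white, so it has one more vertex of the fourth kind in Table~\ref{tab:weights} than of the fifth kind. Since $\alpha(q,q^{-1})=0$ and $\beta(q,q^{-1})=1$, Proposition~\ref{prop:bijection} gives
\begin{equation}\label{eq:homogeneous}
Z_n(q,\dots,q;q^{-1},\dots,q^{-1})=q^{-n}\,\Psi_nG_n.
\end{equation}

Next, we read a vertex as an operator from the pair (west, south) to the pair (north, east). Consider several adjacent strands, each black or white, together with the way in which the strands of each colour are connected. Let $U_i$ act on the strands $i$ and $i+1$ as follows. If they have the same colour, it attaches a $\beta$-tile, which is the Temperley--Lieb generator for that colour. Otherwise, it acts on the two colourings $\bullet\circ$ and $\circ\bullet$ by the matrix
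$\left(\begin{smallmatrix}q^{-1}&1\\1&q\end{smallmatrix}\right)$
and changes no connections. As $\alpha+q^{-1}\beta=y$ and $\alpha+q\beta=x$, Table~\ref{tab:weights} describes the operator
\[
R_i(x,y)=\alpha(x,y)+\beta(x,y)U_i.
\]
We use the same notation for $\alpha(x,y)+\beta(x,y)e_i$ on $V_n$, which is the case of one colour.

\begin{lem}\label{lem:YBE}
We have $R_i(y,x)R_i(x,y)=\alpha(x,y)\alpha(y,x)$ and the Yang--Baxter equation
\[
R_1(y,z)R_2(x,z)R_1(x,y)=R_2(x,y)R_1(x,z)R_2(y,z).
\]
\end{lem}

\begin{proof}
Clearly $U_i^2=\tau U_i$. We claim that
\begin{equation}\label{eq:Hecke}
U_1U_2U_1-U_1=U_2U_1U_2-U_2.
\end{equation}
On three strands of one colour, both sides vanish. On the colourings $\bullet{\bullet}\circ$, $\bullet{\circ}\bullet$, $\circ{\bullet}\bullet$, we have
\[
U_1=\begin{pmatrix}e&0&0\\0&q^{-1}&1\\0&1&q\end{pmatrix},\qquad
U_2=\begin{pmatrix}q^{-1}&1&0\\1&q&0\\0&0&e\end{pmatrix},
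\]
where $e$ is the generator on the two black strands. Using $e^2=\tau e$, both sides of \eqref{eq:Hecke} evaluate to $(q^{a+b}e)_{-1\le a,b\le1}$. The remaining case follows by exchanging the colours and inverting $q$.

Writing arguments as subscripts, direct expansion gives
\[
\alpha_{yz}\beta_{xy}+\beta_{yz}\alpha_{xy}+\tau\beta_{xy}\beta_{yz}=y\beta_{xz},
\qquad
\alpha_{xy}\alpha_{yz}-\beta_{xy}\beta_{yz}=y\alpha_{xz}.
\]
The first identity for $z=x$ proves the first assertion. By \eqref{eq:Hecke} and both identities, the two sides of the Yang--Baxter equation differ by $(\alpha_{xz}\cdot y\beta_{xz}-\beta_{xz}\cdot y\alpha_{xz})(U_1-U_2)=0$.
\end{proof}

To state the recursion for $Z_n$, we need some notation, which we set up in slightly greater generality for later use. For $r+s=2n$, let
\begin{equation}\label{eq:z}
(z_1,\dots,z_{2n})=(q^{-2}x_1,\dots,q^{-2}x_r,y_1,\dots,y_s).
\end{equation}
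Let $\varphi_k\colon V_{n-1}\to V_n$ insert the arc $\{k,k+1\}$. Let $\varepsilon\colon V_n\to V_{n-1}$ join the points $2n$ and $1$ and renumber the remaining points in increasing order. For $r,s\ge1$, we define
\[
\iota=R_r(y_1,z_r)\cdots R_2(y_1,z_2)\,\varphi_1,\qquad
\kappa=\varepsilon\,R_{2n-1}(y_1,y_s)\cdots R_{r+1}(y_1,y_2).
\]
Thus $\iota$ lays a new line from point $1$ to point $r+1$ across the strands $2,\dots,r$. Similarly, $\kappa$ leads strand $r+1$ across the strands $r+2,\dots,2n$ and joins it to strand $1$.

\begin{lem}\label{lem:Z}
Let $r=s=n$.
\begin{enumerate}
\item The operator $Z_n$ is a polynomial in $x_1$ of degree at most $n-1$.
\item For $1\le j<n$, we have $R_{n+j}(y_j,y_{j+1})\,Z_n=Z_n|_{y_j\leftrightarrow y_{j+1}}\,R_{n+j}(y_j,y_{j+1})$.
\item We have $Z_n|_{x_1=y_1}=q^{n-1}y_1\,\iota\,Z_{n-1}(x_2,\dots,x_n;y_2,\dots,y_n)\,\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
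All vertex weights have degree at most $1$ in $x_1$, and row $1$ contains a vertex whose weight is some $y_j$. This proves (i).

For (ii), attach a vertex with parameters $(y_j,y_{j+1})$ to the top ends of the columns $j$ and $j+1$. These ends are black, so the vertex acts on $\pb$ by $R_{n+j}(y_j,y_{j+1})$. The Yang--Baxter equation moves it down through all rows and exchanges the two column parameters. At the bottom it is white, and it acts on $\pw$ by the same operator. This operator is self-adjoint, and (ii) follows.

For (iii), note that $\beta(x_1,y_1)=0$. The southwest vertex is therefore of the fourth kind and has weight $y_1$. This forces the other vertices of row $1$ to be white and the other vertices of column $1$ to be black. What remains is an arbitrary configuration of order $n-1$. Row $1$ leads from the white endpoint $n+1$ across the white strands $n+2,\dots,2n$ to the white endpoint $1$, so it acts on $v$ by $\kappa$. Column $1$ leads from the black endpoint $1$ across the black strands $2,\dots,n$ to the black endpoint $n+1$. A clockwise quarter turn exchanges the two tiles. By \eqref{eq:crossing}, it turns a black vertex with parameters $(x_i,y_1)$ into $q$ times a black vertex with parameters $(y_1,z_i)$. Hence column $1$ acts by $q^{n-1}\iota$.
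\end{proof}

\section{The transfer matrix}\label{sec:transfer}

In this section, there is only one colour. The arguments are standard in the theory of loop models, see \cite{DZ05} for $\tau=1$. We include them because we need the exact constants.

Surround the disc by a ring of $2n$ vertices. The south edge of vertex $k$ is attached to point $k$, its north edge is the new point $k$, and its east edge is the west edge of vertex $k+1$. Let $\Theta(c_1,\dots,c_{2n})$ be the operator on $V_n$ obtained by summing over all choices of tiles, where at vertex $k$ the $\alpha$-tile has weight $c_k$ and the $\beta$-tile has weight $1$.

\begin{lem}\label{lem:ring}
The operator $\Theta$ has the following properties.
\begin{enumerate}
\item We have $\Theta(c,\dots,c)=t(c)$.
\item If $n\ge2$, $1\le k<2n$ and $1+\tau c_k+c_kc_{k+1}=0$, then
\[
\Theta(c_1,\dots,c_{2n})\,\varphi_k=c_{k+1}\,\varphi_k\,\Theta(c_1,\dots,c_{k-1},c_{k+2},\dots,c_{2n}).
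\]
\item The operator $\Theta(0,-q^{-1},\dots,-q^{-1})$ is the scalar $(-1)^nq^{-n-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
A ring of $\beta$-tiles is $\sigma$, and a ring of $\alpha$-tiles is $\sigma^{-1}$. In any other ring, a maximal run of $\alpha$-tiles at $k,\dots,l$ joins the old points $l$ and $l+1$, joins the new points $k-1$ and $k$, and sends $i$ to $i+1$ for $k\le i<l$. This is also the effect of $\sigma e_k\cdots e_l$ on these points, which proves (i).

For (ii), suppose that the south edges of the vertices $k$ and $k+1$ are joined. The pairs of tiles $(\beta,\beta)$, $(\alpha,\beta)$ and $(\alpha,\alpha)$ give the same connections. Their weights are $1$, $\tau c_k$ and $c_kc_{k+1}$, so they cancel. The pair $(\beta,\alpha)$ has weight $c_{k+1}$. It joins the new points $k$ and $k+1$, and it connects vertex $k-1$ to vertex $k+2$.

For $n=1$, the operator in (iii) is $1-q^{-1}\tau=-q^{-2}$. For $n\ge2$, every link pattern has an arc $\{k,k+1\}$ with $2\le k<2n$. Since $1-\tau q^{-1}+q^{-2}=0$, part (ii) removes this arc at the cost of a factor $-q^{-1}$, and (iii) follows by induction.
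\end{proof}

The \emph{inhomogeneous transfer matrix} $T$ and its normalization $\Tn$ are
\[
\Tn(\zeta)=\Theta\bigl(\gamma(\zeta,z_1),\dots,\gamma(\zeta,z_{2n})\bigr),\qquad
T(\zeta)=\prod_{k=1}^{2n}\beta(\zeta,z_k)\;\Tn(\zeta).
\]
Thus $T(\zeta)$ is the ring in which vertex $k$ has the parameters $(\zeta,z_k)$. It is a polynomial in $\zeta,z_1,\dots,z_{2n}$.

\begin{lem}\label{lem:T}
The transfer matrix has the following properties.
\begin{enumerate}
\item The operators $T(\zeta)$ and $T(\zeta')$ commute.
\item For $1\le k<2n$, we have $R_k(z_k,z_{k+1})\,T(\zeta)=T(\zeta)|_{z_k\leftrightarrow z_{k+1}}\,R_k(z_k,z_{k+1})$.
\item For all $k$, we have $T(q^2z_k)\,T(z_k)=q^{2n}\prod_{l=1}^{2n}\alpha(z_k,z_l)\alpha(z_l,z_k)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), let the two rings cross twice, which multiplies by a nonzero scalar according to Lemma~\ref{lem:YBE}. Move one crossing once around the disc by the Yang--Baxter equation, and cancel the two crossings again. This exchanges the rings. Part (ii) is a single application of the Yang--Baxter equation.

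In (iii), we may assume $k=1$ by rotating the labels. At vertex $1$, only the $\alpha$-tile survives if $\zeta=z_1$, and only the $\beta$-tile survives if $\zeta=q^2z_1$. Using \eqref{eq:crossing} in the second case, we obtain
\begin{align*}
T(z_1)&=z_1\,\sigma^{-1}R_{2n-1}(z_1,z_{2n})\cdots R_1(z_1,z_2),\\
T(q^2z_1)&=q^{2n}z_1\,R_1(z_2,z_1)\cdots R_{2n-1}(z_{2n},z_1)\,\sigma.
\end{align*}
The product telescopes by Lemma~\ref{lem:YBE}.
\end{proof}

\section{Proof of Theorems~\ref{thm:intertwine} and~\ref{thm:det}}\label{sec:proof}

We construct a determinant of transfer matrices that has the three properties in Lemma~\ref{lem:Z}. Its shape is modelled on a known form of the Izergin--Korepin determinant \cite{FW12}, in which we replace a scalar function by $\Tn$. For $r+s=2n$ and $z_1,\dots,z_{2n}$ as in \eqref{eq:z}, let $d(\zeta)=\prod_{j=1}^s\beta(\zeta,y_j)$ and
\begin{equation}\label{eq:D}
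D_{r,s}=\frac{\prod_{i=1}^rd(x_i)}{\prod_{1\le i<k\le r}(x_k-x_i)}\;
\det_{1\le i,j\le r}\Bigl(x_i^{j-1}\bigl(\Tn(x_i)-(-1)^nq^{2(r-j)-n-1}\bigr)\Bigr),
\end{equation}
with $D_{0,0}=1$. The entries commute by Lemma~\ref{lem:T}~(i).

\begin{lem}\label{lem:D}
Let $r\ge1$ and $s\ge0$.
\begin{enumerate}
\item The operator $D_{r,s}$ is a polynomial in $x_1$ of degree at most $s-1$. In particular, $D_{r,0}=0$.
\item For $1\le j<s$, we have $R_{r+j}(y_j,y_{j+1})\,D_{r,s}=D_{r,s}|_{y_j\leftrightarrow y_{j+1}}\,R_{r+j}(y_j,y_{j+1})$.
\item For $s\ge1$, we have $D_{r,s}|_{x_1=y_1}=q^{r-1}y_1\,\iota\,D_{r-1,s-1}(x_2,\dots,x_r;y_2,\dots,y_s)\,\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
We first rewrite \eqref{eq:D} as a sum. By \eqref{eq:crossing},
\begin{equation}\label{eq:S}
S_k\coloneqq d(x_k)\Tn(x_k)=\frac{q^r\,T(x_k)}{\prod_{i=1}^r\alpha(x_i,x_k)}.
\end{equation}
The $(i,j)$ entry of the determinant is $x_i^{j-1}\Tn(x_i)+(-1)^{n-1}q^{2r-n-3}(q^{-2}x_i)^{j-1}$. We expand by linearity in the rows and let $I$ be the set of rows in which the second summand is chosen. Each term is a multiple of the Vandermonde determinant with $x_i$ replaced by $q^{-2}x_i$ for $i\in I$. This replacement multiplies the Vandermonde determinant by $q^{-|I|(|I|-1)}\prod_{i\in I,\,k\notin I}(-q^{-1}\gamma(x_i,x_k))$. Therefore
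\begin{equation}\label{eq:sum}
D_{r,s}=\sum_{I\subseteq\{1,\dots,r\}}(-q)^{(r-n-2)|I|}\prod_{i\in I,\,k\notin I}\gamma(x_i,x_k)\prod_{i\in I}d(x_i)\prod_{k\notin I}S_k,
\end{equation}
where $k$ ranges over $\{1,\dots,r\}$.

To prove (i), we show that all denominators cancel. Consider a term of \eqref{eq:sum} and a factor $\alpha(x_i,x_k)$ in the denominator of $S_k$, where $k\notin I$.
\begin{itemize}
\item If $i\in I$, it cancels against the numerator of $\gamma(x_i,x_k)$.
\item If $i=k$, it equals $x_k$, which divides the weights of vertex $k$ in $T(x_k)$.
\item If $i\notin I$ and $i\ne k$, it divides $T(x_i)T(x_k)$. Indeed, $\alpha(x_i,x_k)=0$ means $x_k=z_i$. In that case $T(x_i)T(x_k)=T(q^2z_i)T(z_i)$, which vanishes by Lemma~\ref{lem:T}~(iii) because $\alpha(z_i,z_k)=q^{-2}\alpha(x_i,x_k)=0$.
\end{itemize}
The linear forms $\alpha(x_i,x_k)$ are pairwise coprime. So $D_{r,s}$ has at most simple poles along the hyperplanes $x_i=x_k$, and no others. At a generic point of such a hyperplane, the entries in \eqref{eq:D} are regular and two rows coincide. Hence $D_{r,s}$ is a polynomial.

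Now let $x_1\to\infty$ in \eqref{eq:D}. The rows $2,\dots,r$ stay bounded, as they depend on $x_1$ only through $\gamma(x_i,z_1)$. We have $\gamma(x_1,z_1)=0$ and $\gamma(x_1,z_l)=-q^{-1}+O(x_1^{-1})$ for $l\ge2$. By Lemma~\ref{lem:ring}~(iii),
\[
\Tn(x_1)=(-1)^nq^{-n-1}+O(x_1^{-1}).
\]
Thus every entry of the first row, including the last one, is $O(x_1^{r-2})$. The prefactor is $O(x_1^{s-r+1})$, and (i) follows.

Part (ii) is immediate from Lemma~\ref{lem:T}~(ii), since all scalars in \eqref{eq:D} are symmetric in $y_1,\dots,y_s$.

For (iii), set $x_1=y_1=y$, so that $z_1=q^{-2}y$ and $z_{r+1}=y$. A prime indicates that $x_1$ and $y_1$ are omitted. As $d(x_1)=0$, only the terms with $1\notin I$ remain in \eqref{eq:sum}. In $T(y)$, vertex $1$ carries the $\beta$-tile with weight $q^{-1}y$, and vertex $r+1$ carries the $\alpha$-tile with weight $y$. These two tiles cut the ring into the two lines that define $\iota$ and $\kappa$. So $T(y)=q^{-1}y^2\,\iota\kappa$, and
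\begin{equation}\label{eq:S1}
S_1=\frac{q^{r-1}y}{\prod_{i=2}^r\alpha(x_i,y)}\;\iota\kappa.
\end{equation}
By Lemma~\ref{lem:T}~(ii), commuting $\Tn(\zeta)$ past the operators $R_k$ in $\iota$ moves the parameter $y$ to the second position. Since $\gamma(\zeta,y)=-\tau-1/\gamma(\zeta,q^{-2}y)$, Lemma~\ref{lem:ring}~(ii) then gives $\Tn(\zeta)\,\iota=\gamma(\zeta,y)\,\iota\,\Tn'(\zeta)$. Consequently, for $i,k\ge2$,
\[
S_k\,\iota=\alpha(x_k,y)\,\iota\,S_k',\qquad
\gamma(x_i,x_1)\,d(x_i)=\alpha(x_i,y)\,d'(x_i).
\]
We place $S_1$ at the right end of each term of \eqref{eq:sum} and move $\iota$ to the left. Every index $i\ge2$ contributes a factor $\alpha(x_i,y)$, whether or not it lies in $I$, and these factors cancel the denominator of \eqref{eq:S1}. As $r-n$ is the same for $D_{r,s}$ and $D_{r-1,s-1}$, the remaining sum is \eqref{eq:sum} for $D_{r-1,s-1}$.
\end{proof}

We arrive at the inhomogeneous form of Theorem~\ref{thm:det}. Its second assertion will be used in Section~\ref{sec:robbins}.

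\begin{thm}\label{thm:inhom}
For every positive integer $n$, we have $Z_n=D_{n,n}$ and $D_{n+1,n-1}=0$.
\end{thm}

\begin{proof}
We use induction on $n$, starting from $Z_0=D_{0,0}$ and $D_{2,0}=0$. Let $N=Z_n-D_{n,n}$ and $s=n$, or let $N=D_{n+1,n-1}$ and $s=n-1$. By parts (iii) of Lemmas~\ref{lem:Z} and~\ref{lem:D}, $N$ vanishes at $x_1=y_1$. The operators $R_k(y_j,y_{j+1})$ are invertible and independent of $x_1$. So parts (ii) show successively that $N$ vanishes at $x_1=y_2,\dots,y_s$. By parts (i), $N$ is a polynomial in $x_1$ of degree less than $s$, and hence $N=0$.
\end{proof}

It remains to take the homogeneous limit. If all $z_k$ equal $q^{-1}$, then Lemma~\ref{lem:ring}~(i) gives $\Tn(\zeta)=t(c)$, where
\begin{equation}\label{eq:c}
c=\gamma(\zeta,q^{-1})=\frac{q-\zeta}{q\zeta-1},\qquad \zeta=\frac{q+c}{1+qc}.
\end{equation}
For $c'=-\tau-1/c$, we have
\begin{equation}\label{eq:moebius}
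c\,(q+c')=-q^{-1}(q+c),\qquad c\,(1+qc')=-q\,(1+qc).
\end{equation}
We write $\langle c^i\rangle$ for the extraction of the coefficient of $c^i$. For a power series $g$ with commuting coefficients and a basis $p_1,\dots,p_n$ of the polynomials of degree less than $n$, let
\begin{equation}\label{eq:Delta}
\Delta_n(g)=\frac{\det_{1\le i,j\le n}\Bigl(\langle c^{i-1}\rangle\bigl(q\,g(c)\,p_j(c)+q^{-1}c^{n-1}p_j(c')\bigr)\Bigr)}{\det_{1\le i,j\le n}\bigl(\langle c^{i-1}\rangle\,p_j(c)\bigr)}.
\end{equation}
By linearity, this does not depend on the basis. It is a polynomial in the first $n$ coefficients of $g$. The choice $p_j=c^{j-1}$ shows that $\Delta_n(t)$ is the right-hand side of \eqref{eq:det}.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
In $D_{n,n}$, set all $y_j=q^{-1}$ and let all $x_i$ tend to $q$. Then $d(x_i)\to1$. The operator $\Tn(\zeta)$ is regular in all its variables near $\zeta=q$, $z_k=q^{-1}$. We cancel the Vandermonde product in \eqref{eq:D} by replacing the rows with successive divided differences in $\zeta$, which tend to Taylor coefficients. By \eqref{eq:homogeneous} and Theorem~\ref{thm:inhom},
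\[
q^{-n}\Psi_nG_n=\frac{\det_{1\le i,j\le n}\Bigl(\langle(\zeta-q)^{i-1}\rangle\,\zeta^{j-1}\bigl(t(c)-(-1)^nq^{n-1-2j}\bigr)\Bigr)}{\det_{1\le i,j\le n}\bigl(\langle(\zeta-q)^{i-1}\rangle\,\zeta^{j-1}\bigr)},
\]
where the denominator equals $1$. We now expand in $c$ instead of $\zeta-q$, and we multiply all series by $(1+qc)^{n-1}$. Each of these operations multiplies both matrices from the left by the same invertible triangular matrix, so the quotient is unchanged. The factor $\zeta^{j-1}$ becomes $p_j(c)=(q+c)^{j-1}(1+qc)^{n-j}$, and \eqref{eq:moebius} gives
\[
-(-1)^nq^{n-1-2j}\,p_j(c)=q^{-2}c^{n-1}p_j(c').
\]
Thus the quotient is $q^{-n}\Delta_n(t)$. Both sides of \eqref{eq:det} are Laurent polynomials in $q$, so the identity also holds for every nonzero complex $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intertwine}]
By \eqref{eq:det}, the operator $\Psi_nG_n$ commutes with $H=t_0^{-1}t_1$. Since the $e_i$ are self-adjoint, we have $G_nH=H^{\mathsf T}G_n$, and therefore $H\Psi_nG_n=\Psi_nH^{\mathsf T}G_n$. Cancelling $G_n$ over $\mathbb Q(\tau)$ gives $H\Psi_n=\Psi_nH^{\mathsf T}$. This is the assertion in matrix form. As an identity of polynomials, it holds for every value of $\tau$.
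\end{proof}

\section{Modified Robbins polynomials and the proof of Theorem~\ref{thm:spectrum}}\label{sec:robbins}

We follow the notation of \cite{FH25}. The antisymmetrizer $\asym$ is the signed sum over all permutations of the indices of $X_1,\dots,X_n$.

\begin{dfn}
For a sequence $\boldsymbol k=(k_1,\dots,k_n)$ of integers, the \emph{modified Robbins polynomial} is
\[
R^{\ast}_{\boldsymbol k}(X_1,\dots,X_n;u,v,w)=
\frac{\asym\left[\prod_{i<j}(uX_iX_j+v+wX_i)\prod_{i=1}^nX_i^{k_i}\right]}{\prod_{i<j}(X_j-X_i)}.
\]
\end{dfn}

For strictly increasing $\boldsymbol k$, it is a generating function of monotone triangles with bottom row $\boldsymbol k$, see \cite{FS23}. For $\boldsymbol k=(0,1,\dots,n-1)$, these triangles correspond to the ASMs of order~$n$.

\begin{lem}\label{lem:robbins}
If $g(c)=q^{-1}\prod_{j=1}^n\dfrac{c+X_j+\tau cX_j}{1-cX_j}$, then $\Delta_n(g)$ is the right-hand side of \eqref{eq:eigenvalue}.
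\end{lem}

The numerator and the denominator of each factor are the two six-vertex weights from \cite{FH25} that were mentioned in the introduction, with $w=\tau$.

\begin{proof}
Both sides are polynomials in the $X_j$, so we may take these to be indeterminates. We use the basis $p_j=\prod_{l\ne j}(1-cX_l)$ in \eqref{eq:Delta}. Let $A(c)=\prod_l(c+X_l+\tau cX_l)$ and $Y_j=-\tau-X_j^{-1}$. Then
\begin{align*}
q\,g(c)\,p_j(c)+q^{-1}c^{n-1}p_j(c')
&=A(c)\left(\frac1{1-cX_j}+\frac{q^{-1}}{c+X_j+\tau cX_j}\right)\\
&=\frac{A(c)(1+qc)(X_j+q^{-1})}{X_j(1-cX_j)(1-cY_j)}.
\end{align*}
A series that is common to all $n$ columns contributes the $n$th power of its constant term to the determinant. Hence the denominator of \eqref{eq:Delta} is $\prod_{i<j}(X_j-X_i)$, and the numerator is
\[
\prod_{j=1}^nX_j^{n-1}(X_j+q^{-1})\;\det_{1\le i,j\le n}\left(\frac{X_j^i-Y_j^i}{X_j-Y_j}\right).
\]
We now use an identity from \cite{FS23}, in which the $X_j$ and $Y_j$ are permuted simultaneously:
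\[
\det_{1\le i,j\le n}\left(\frac{X_j^i-Y_j^i}{X_j-Y_j}\right)=\asym\Bigl[\,\prod_{i<j}(X_j-Y_i)\Bigr].
\]
To verify it, add multiples of the other rows to the last row so that the $n$th power is replaced by the monic polynomial with roots $Y_1,\dots,Y_n$. The entries of the last row become $\prod_{i\ne j}(X_j-Y_i)$, and expansion along this row proves the identity by induction. Since $X_j-Y_i=(X_iX_j+1+\tau X_i)/X_i$, the lemma follows.
\end{proof}

Next, we deduce Baxter's equation from Theorem~\ref{thm:inhom}, so that no completeness assumption on the Bethe ansatz is needed. Checking this equation at the inhomogeneities is a device from Sklyanin's separation of variables \cite{Skl92}.

\begin{lem}\label{lem:baxter}
For every nonzero complex $q$ and every eigenvalue $\theta(c)$ of $t(c)$, equation~\eqref{eq:TQ} has a nonzero polynomial solution of degree at most $n$.
\end{lem}

\begin{proof}
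Suppose first that $q^2\ne1$. Choose $z_1,\dots,z_{2n}$ so that the $4n$ numbers $z_k$ and $x_k=q^2z_k$ are distinct. Put $a(\zeta)=\prod_l\alpha(\zeta,z_l)$ and $b(\zeta)=\prod_l\beta(\zeta,z_l)$. Let $\vartheta(\zeta)$ be an eigenvalue of the commuting family $T(\zeta)$. By Lemma~\ref{lem:T}~(ii), it remains an eigenvalue when the $z_k$ are permuted. The identity $D_{n+1,n-1}=0$ therefore shows that all maximal minors of the matrix
\[
\left(x_k^j\left(\frac{\vartheta(x_k)}{b(x_k)}-(-1)^nq^{n-1-2j}\right)\right)_{1\le k\le2n,\ 0\le j\le n}
\]
vanish. A nonzero vector in its kernel gives a polynomial $P$ of degree at most $n$ with
\begin{equation}\label{eq:points}
\vartheta(x_k)P(x_k)=(-1)^nq^{n-1}b(x_k)P(z_k)\qquad(1\le k\le2n).
\end{equation}
We claim that
\begin{equation}\label{eq:TP}
\vartheta(\zeta)P(\zeta)=(-1)^nq^{n-1}b(\zeta)P(q^{-2}\zeta)+(-1)^nq^{1-n}a(\zeta)P(q^2\zeta).
\end{equation}
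At $\zeta=x_k$, this is \eqref{eq:points}, because $a(x_k)=0$. By Lemma~\ref{lem:T}~(iii) and \eqref{eq:crossing}, we have $\vartheta(x_k)\vartheta(z_k)=a(z_k)b(x_k)$. Multiplying \eqref{eq:points} by $\vartheta(z_k)/b(x_k)$ thus gives \eqref{eq:TP} at $\zeta=z_k$, where $b$ vanishes. Both sides of \eqref{eq:TP} have degree at most $3n$ and agree at $4n$ points, which proves the claim.

Now let all $z_k$ tend to $q^{-1}$ along a sequence of admissible choices. For each choice, triangularize the family $T(\zeta)$ by a unitary matrix. For each diagonal entry, normalize the coefficient vector of $P$ to have length $1$. By compactness, these data converge along a subsequence. So \eqref{eq:TP} has a nonzero solution for every eigenvalue of the homogeneous transfer matrix.

In the homogeneous case, $\vartheta/b=\theta(c)$ and $a/b=c^{2n}$, with $c$ as in \eqref{eq:c}. Let $Q(c)=(1+qc)^nP(\zeta)$. By \eqref{eq:moebius} and the identities $q(\tau+c)-1=q(q+c)$ and $\tau+c-q=q^{-1}(1+qc)$,
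\[
c^nQ(c')=(-q)^n(1+qc)^nP(q^{-2}\zeta),\qquad
(\tau+c)^nQ\!\left(\frac{-1}{\tau+c}\right)=q^{-n}(1+qc)^nP(q^2\zeta).
\]
Hence \eqref{eq:TP} turns into \eqref{eq:TQ}. The case $q^2=1$ follows by applying the same compactness argument to \eqref{eq:TQ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
Up to a scalar, the polynomial from Lemma~\ref{lem:baxter} has the form $Q(c)=c^m\prod_{j=1}^l(1-cX_j)$ with $X_j\ne0$ and $m+l\le n$. Then
\[
c^nQ(c')=c^{n-m-l}(-1-\tau c)^m\prod_{j=1}^l(c+X_j+\tau cX_j).
\]
We have $\theta(0)\ne0$, as $t_0$ is invertible. Comparing the orders of vanishing at $c=0$ in \eqref{eq:TQ} gives $l=n-2m$. Dividing \eqref{eq:TQ} by $Q(c)$, we obtain
\[
\theta(c)\equiv q^{-1}(-1-\tau c)^m\prod_{j=1}^{n-2m}\frac{c+X_j+\tau cX_j}{1-cX_j}\pmod{c^n}.
\]
By Theorem~\ref{thm:det}, $\Lambda(\theta)=\Delta_n(\theta)$, and this depends only on $\theta$ modulo $c^n$. For $m=0$, the assertion is therefore Lemma~\ref{lem:robbins}. For $m>0$, a pair $\lambda,\,-1/(\lambda+\tau)$ contributes the factor
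\[
-\frac{c+\lambda+\tau c\lambda}{c+\lambda+\tau}
\]
to the series $g$ in that lemma. As $\lambda\to\infty$, this factor tends to $-1-\tau c$ coefficientwise. Hence $\Delta_n(g)$ tends to $\Delta_n(\theta)$.
\end{proof}

\section{How to recover the Razumov--Stroganov correspondence}\label{sec:recover}

For $\tau>0$, the matrix of $H$ is nonnegative and, as is well known, irreducible. Its largest eigenvalue is therefore simple and has a positive eigenvector $\psi$, the \emph{ground state} of the dense $O(\tau)$ loop model.

\begin{cor}\label{cor:ground}
For every $\tau>0$, there is a constant $\Lambda>0$ such that
\[
\sum_{F\in\FPL(n)}\tau^{\ell(F)}\bigl(\pw(F),\psi\bigr)\,\pb(F)=\Lambda\psi.
\]
\end{cor}

\begin{proof}
The left-hand side is $\Psi_nG_n\psi$. The matrix $\Psi_nG_n$ is nonnegative and nonzero, and it commutes with $H$, so it preserves the line spanned by $\psi$.
\end{proof}

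The constant $\Lambda$ is given by Theorem~\ref{thm:spectrum}. If $\tau=1$, then all entries of $G_n$ equal $1$, so $(\pw(F),\psi)$ does not depend on $F$. Moreover, all column sums of $H$ equal $2n$. Corollary~\ref{cor:ground} then reduces to \eqref{eq:RS}. This explains the special role of $\tau=1$: the meander matrix has rank one there, and the white paths decouple.

The same argument works with spectral parameters. Di Francesco and Zinn-Justin \cite{DZ05} showed that, for $\tau=1$, the suitably normalized components of the ground state of $T(\zeta)$ add up to the Izergin--Korepin partition function. We obtain each individual component as a sum over configurations.

\begin{cor}\label{cor:inhomRS}
Let $q=\exp(\pi\mathrm i/3)$, and let $z_1,\dots,z_{2n}$ be as in \eqref{eq:z} with $r=s=n$. Let $\psi=\sum_C\wt(C)\,\pb(C)$, summed over all two-coloured six-vertex model configurations of order $n$. Then
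\[
T(\zeta)\,\psi=\prod_{k=1}^{2n}\bigl(\alpha(\zeta,z_k)+\beta(\zeta,z_k)\bigr)\,\psi.
\]
\end{cor}

\begin{proof}
Since $\tau=1$, we have $Z_nv=\Sigma(v)\,\psi$, where $\Sigma(v)$ is the sum of the coefficients of $v$. Applying $T(\zeta)$ multiplies $\Sigma(v)$ by the displayed product. By Theorem~\ref{thm:inhom}, $Z_n$ commutes with $T(\zeta)$, and the assertion follows.
\end{proof}

Only the first step of our proof is bijective. Both sides of Theorem~\ref{thm:intertwine} are signless sums over $\FPL(n)\times\{1,\dots,2n\}$, which suggests the following.

\begin{prob}
Prove Theorem~\ref{thm:intertwine} by an explicit permutation of $\FPL(n)\times\{1,\dots,2n\}$.
\end{prob}

The Izergin--Korepin determinant belongs to Cauchy-type identities, whereas the Pfaffian for diagonally symmetric ASMs belongs to the Littlewood-type identity of \cite{FH25}. Theorem~\ref{thm:inhom} lifts the former to an identity of operators.

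\begin{prob}
Find an analogue of Theorem~\ref{thm:inhom} for diagonally symmetric ASMs that lifts the Pfaffian of \cite{FH25}.
\end{prob}

\end{document}
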